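\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\HH}{\mathcal H}
\newcommand{\BB}{\mathcal B}
\newcommand{\NN}{\mathcal N}
\newcommand{\TT}{\mathcal T}
\newcommand{\mm}{\mathfrak m}
\newcommand{\bb}{\mathsf b}
\newcommand{\cc}{\mathsf c}
\newcommand{\jp}[1]{\langle #1\rangle}

\begin{document}

\title[Gravity-capillary waves in finite depth]{Global solutions of the three-dimensional gravity-capillary water-wave system in finite depth, with weak surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global regularity and scattering for small, localized, irrotational solutions of the three-dimensional water-wave system with gravity, surface tension and a flat bottom, for every Bond number $0<\beta<1/3$. In this range the linear waves decay slowly and the time resonances form a hypersurface, as in infinite depth. In addition, the space-time resonances move with $\beta$ and can degenerate, and long waves resonate with short waves of the same speed.

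We use the two mechanisms that Deng, Ionescu, Pausader and Pusateri introduced for infinite depth: the cubic energy flux is depleted near the time resonances, and the resonant hypersurface has a curvature which gives a gain in $L^2$. We combine them with a trilinear estimate that is insensitive to space-time resonances. It loses a power of $\log t$, which we absorb by proving convergence of the profile at a faster logarithmic rate.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Waves on a layer of water are driven by gravity and by surface tension, and they feel the bottom once their length is comparable to the depth. A basic question is whether a small localized disturbance of still water remains smooth and disperses. For three-dimensional irrotational flows the answer is known to be positive when any one of these three effects is removed. In this paper we keep all three, and treat the regime of weak surface tension. For water, this is the regime in which the depth exceeds about five millimeters.

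\subsection{The water-wave system over a flat bottom}
We choose units in which the density, the gravitational constant and the depth are equal to $1$. The only remaining parameter is the coefficient of surface tension $\beta$, the Bond number. The fluid occupies the region $\{(x,y)\in\R^2\times\R:-1<y<h(x,t)\}$, and $\psi$ denotes the trace of the velocity potential on the free surface. The equations are (see \cite{CS,La})
\begin{equation}\label{WW}
\begin{cases}
\partial_th=G(h)\psi,\\[1mm]
\partial_t\psi=-h+\beta\,\mathrm{div}\dfrac{\nabla h}{\sqrt{1+|\nabla h|^2}}-\dfrac{|\nabla\psi|^2}{2}+\dfrac{(G(h)\psi+\nabla h\cdot\nabla\psi)^2}{2(1+|\nabla h|^2)} .
\end{cases}
\end{equation}
Here $G(h)$ is the Dirichlet--Neumann operator with a Neumann condition on the bottom, so $G(0)=|D|\tanh|D|$. This is the Hamiltonian system associated with
\begin{equation}\label{Ham}
H=\frac12\int\psi\,G(h)\psi\,dx+\frac12\int h^2dx+\beta\int\big(\sqrt{1+|\nabla h|^2}-1\big)dx .
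\end{equation}
Let $p(r)=\sqrt{1+\beta r^2}$, $q(r)=\sqrt{r\tanh r}$, $\lambda=pq$, and
\[
U:=p(|D|)h+iq(|D|)\psi,\qquad \Lambda:=\lambda(|D|).
\]
The linearized system is $(\partial_t+i\Lambda)U=0$.

\subsection{The main theorem}
Let $\Omega=x_1\partial_2-x_2\partial_1$ and $\omega(r)=(\jp r/r)^{1/2}$. For integers $j\ge0$ we define
\[
\|U\|_{\HH^j}^2:=\sum_{b\le j}\big\|\omega(|D|)\jp D^{3(j-b)/2}\Omega^bU\big\|_{L^2}^2 .
\]

\begin{theorem}\label{main}
Assume that $0<\beta<1/3$. There are an integer $n$ and a number $\bar\e>0$ such that if
\begin{equation}\label{data}
\|U_0\|_{\HH^n}+\|\jp xU_0\|_{L^2}=\e\le\bar\e ,
\end{equation}
then \eqref{WW} has a unique global solution $U\in C(\R;\HH^{n-1})$ with $U(0)=U_0$. It satisfies
\[
\sup_{t\in\R}\|U(t)\|_{\HH^n}+\|U\|_{L^2(\R;L^\infty)}\lesssim\e .
\]
Moreover, there are $f_\pm\in\HH^n$ such that $e^{it\Lambda}U(t)\to f_\pm$ in $\HH^{n-1}$ as $t\to\pm\infty$.
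\end{theorem}

\begin{remark}
(i) No value of $\beta\in(0,1/3)$ is excluded. The norms in \eqref{data} are finite for all Schwartz functions $h_0,\psi_0$, and there is no condition on their integrals.

(ii) The convergence we prove is logarithmic: $\|e^{it\Lambda}U(t)-f_\pm\|_{\HH^0}\lesssim\e(\log|t|)^{1-M}$ for $\pm t\ge2$, where $M$ is a large constant. We do not obtain a power rate of pointwise decay. The number $n$ depends on $\beta$ and is not optimized.
\end{remark}

\subsection{Background}
The local theory for \eqref{WW} is well understood, see \cite{ABZ,La} and the references there. Large time results in the long wave regime are in \cite{MZZ}.

In infinite depth, small global solutions in three dimensions were constructed by Germain--Masmoudi--Shatah \cite{GMS1} and Wu \cite{Wu} for gravity waves, and in \cite{GMS2} for capillary waves. For gravity waves with little or no localization see Zheng \cite{Zh} and Ifrim--Pineau--Tataru \cite{IPT}. The problem with both forces was solved by Deng--Ionescu--Pausader--Pusateri \cite{DIPP}, which is the starting point of our work. For periodic interfaces see \cite{IP,FMM}.

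Over a flat bottom, Wang proved global regularity for gravity waves \cite{Wa1} and for capillary waves \cite{Wa2}. In these two problems the linear waves decay like $1/t$ away from the zero frequency. We know of no previous global result for \eqref{WW} with $0<\beta<1/3$. The loss of convexity of $\lambda$ in this range is an obstacle even for model equations, see \cite{KT}. Some smallness is necessary in Theorem \ref{main}, since fully localized solitary waves exist \cite{BGW}.

\subsection{Main ideas}
Let $\Phi=\pm\lambda(|\xi_1|)\pm\lambda(|\xi_2|)\pm\lambda(|\xi_3|)$, where $\xi_1+\xi_2+\xi_3=0$. The function $\lambda$ has an inflection point $\gamma_0$, so linear waves decay only like $t^{-5/6}$, and the set $\{\Phi=0\}$ is a hypersurface. These are the two difficulties of \cite{DIPP}, and we borrow the two tools developed there to overcome them.
\begin{itemize}
\item \emph{The strongly semilinear structure.} The symbol of the cubic energy flux gains a full derivative on $\{\Phi=0\}$. We use this in the form $\mm=\mm_1\Phi+\mm_2$, see Lemma \ref{depl}.
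\item \emph{The restricted nondegeneracy condition.} Fourier integral operators localized near $\{\Phi=0\}$ satisfy improved $L^2$ bounds where $\Upsilon=\nabla^2_{\xi,\eta}\Phi[\nabla_\xi^\perp\Phi,\nabla^\perp_\eta\Phi]$ does not vanish, see Lemma \ref{L2}.
\end{itemize}
As in \cite{DIPP}, we also propagate many copies of the vector field $\Omega$.

The dispersive analysis of \cite{DIPP} does not carry over. It uses a norm built around a single nondegenerate circle of space-time resonances, which is separated from the other special frequencies. In finite depth these frequencies depend on $\beta$ and can collide. For example, the frequency $r$ at which $\lambda(2r)=2\lambda(r)$ is larger than $\gamma_0$ for small $\beta$, and smaller than $\gamma_0$ for $\beta$ close to $1/3$. Also, $\lambda(r)\approx r$ near $0$, and there is a frequency $\gamma_*>0$ with $\lambda'(\gamma_*)=\lambda'(0)$. This is the long wave--short wave resonance of \cite{DR}. We deal with these issues as follows.

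\emph{(1) A trilinear estimate that ignores space-time resonances.} If one of three waves has one angular derivative, then their interaction over a time $T$ is bounded by their $L^2$ norms times a power of $\log T$. We only need that the three group speeds are not all equal (Lemma \ref{tri}). This is related to the convolution estimates of \cite{BHT}. We work with functions of bounded quadratic variation and with the weight $|D|^{-1/2}$ at low frequencies, as Hadac--Herr--Koch \cite{HHK} did for the KP-II equation.

\emph{(2) Logarithmic rates.} At time $T=2^m$ we compare the profile with its value at the much earlier time $\Theta=2^{m^{2/3}}$. If the profile varies by $m^{-M}$ on the $m$-th dyadic interval, then it is the sum of a smooth part and a remainder of size about $m^{-2M/3}$. Two remainders interact by $m^{-4M/3+C}\ll m^{-M}$, by (1). Any interaction that involves the smooth part is negligible, by the $L^2$ lemma. We need little information on the zeros of $\Upsilon$ for this, and we get it from analyticity.

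\emph{(3) Energy estimates without paralinearization.} We differentiate the equation with $\partial_t$ and $\Omega$, and use the Hessian of $H$ as the energy. Time derivatives have been used in this way before, see \cite{RT,La}. The flux is then expressed by the cubic Hamiltonian, which is explicit. Its depletion exactly compensates for the fact that the quadratic variation of the profile is controlled only with a loss of $3/4$ of a derivative.

\subsection{Organization}
In section \ref{S2} we reduce the theorem to two propositions. Section \ref{S3} describes the nonlinearity, section \ref{S4} contains the trilinear estimates, and in section \ref{S5} we decompose the profile. The two propositions are proved in sections \ref{S6} and \ref{S7}. Sections \ref{S8} and \ref{S9} contain the facts we need about $\lambda$ and $\Upsilon$, and do not depend on the rest of the paper. The expansion of the Hamiltonian is justified in the appendix.

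\section{The main propositions}\label{S2}

Let $P_N$, $N\in2^{\mathbb Z}$, be smooth radial Littlewood--Paley projections. We write $(u,v)=\Re\int u\bar v\,dx$ and
\[
\|U\|_{\BB^j}:=\sum_{b\le j}\sum_N\jp N^{2+3(j-b)/2}\|P_N\Omega^bU\|_{L^\infty}.
\]
In particular $\|U\|_{\BB^0}\lesssim\|U\|_{H^4}$. By Proposition \ref{DN} we have $H(U)=\frac12\|U\|_{L^2}^2+\sum_{k\ge3}H_k(U,\dots,U)$. The forms $H_k$ are symmetric, $\R$-multilinear, invariant under translations and rotations, and satisfy
\begin{equation}\label{Hk}
|H_k(W_1,\dots,W_k)|\le C^k\|W_1\|_{L^2}\|W_2\|_{L^2}\prod_{l\ge3}\|W_l\|_{\BB^0}.
\end{equation}
Define $F_k$ by $(F_k(W_1,\dots,W_{k-1}),W)=kH_k(W_1,\dots,W_{k-1},W)$. Then \eqref{WW} is the equation $\partial_tU=-i\Lambda\nabla H(U)$, that is,
\begin{equation}\label{eq}
(\partial_t+i\Lambda)U=\NN:=-i\Lambda\sum_{k\ge3}F_k(U,\dots,U).
\end{equation}

To avoid questions of local existence, we regularize \eqref{eq} by applying $P_{\le\Gamma}$ to every argument of every $H_k$, $k\ge3$. These projections are bounded in all our norms. They can be absorbed into the functions in every multilinear estimate, so we do not display them. All the bounds below are uniform in $\Gamma\ge1$.

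For a function $g$ from an interval $I$ to a Hilbert space $X$, let
\[
[g]_{I,X}^2:=\sup_{t_0<t_1<\dots}\sum_k\|g(t_{k+1})-g(t_k)\|_X^2,\qquad \|g\|_{V^2(X)}:=\sup_{I}\|g\|_X+[g]_{I,X}.
\]
Let $U$ be a solution of the regularized equation on $[0,T_*]$, with data as in \eqref{data}, and let $f=e^{it\Lambda}U$ be its profile. Let $I_1=[0,4]\cap[0,T_*]$ and $I_m=[2^m,2^{m+1}]\cap[0,T_*]$ for $m\ge2$. We fix a large constant $M$, and then a much larger integer $n$. Our bootstrap assumptions are
\begin{align}
\sup_{t\le T_*}\|U(t)\|_{\HH^n}+\sup_m\,[\jp D^{-3/4}f]_{I_m,\HH^n}&\le\e_1,\label{B1}\\
\sup_m\,m^M[f]_{I_m,\HH^0}&\le\e_1,\label{B2}
\end{align}
where $\e\le\e_1\ll1$.

\begin{proposition}[Energy estimate]\label{PE}
Under these assumptions, the left-hand side of \eqref{B1} is $\lesssim\e+\e_1^{3/2}$.
\end{proposition}

\begin{proposition}[Dispersive estimate]\label{PD}
Under the same assumptions, the left-hand side of \eqref{B2} is $\lesssim\e_1^2$, and $\|U\|_{L^2([0,T_*];L^\infty)}\lesssim\e_1$.
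\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{prod}, the regularized nonlinearity is Lipschitz on a small ball of $\HH^n$. Thus there is a local solution with $f\in C^1(\HH^n)$, and the quantities in \eqref{B1}--\eqref{B2} are continuous in $T_*$. The two propositions, with $\e_1$ a large multiple of $\e$, give global solutions $U^\Gamma$ with uniform bounds.

Let $v=U^\Gamma-U^{\Gamma'}$ with $\Gamma\le\Gamma'$, and let $\mathcal A=\int_0^1H''(U^{\Gamma'}+\theta v)\,d\theta$, where $H''$ is the Hessian of the original Hamiltonian. By Lemma \ref{prod}, $\partial_tv=-i\Lambda(\mathcal Av+e)$ with $\|\Lambda e\|_{L^2}\lesssim\Gamma^{-1}$. The operator $\mathcal A$ is symmetric, and \eqref{Hk} shows that $\mathcal A-I$ and $\partial_t\mathcal A$ are small on $L^2$. Since $i\Lambda$ is skew-symmetric,
\[
\frac d{dt}(\mathcal Av,v)\lesssim\|v\|_{L^2}^2+\Gamma^{-1}\|v\|_{L^2}.
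\]
Therefore $U^\Gamma$ converges in $L^2$, locally uniformly in time, to a solution of \eqref{eq}. The same inequality with $e=0$ gives uniqueness. The bounds pass to the limit by lower semicontinuity, and $\partial_tf\in L^\infty\HH^{n-1}$ by Lemma \ref{prod}. By \eqref{B2} the profile converges in $\HH^0$, hence in $\HH^{n-1}$ by interpolation. Negative times follow by reversibility.
\end{proof}

\subsection{Notation and two linear lemmas}
We write $C_0$ for constants that may change from line to line but do not depend on $M$ or $n$. Implicit constants may depend on $\beta$, $M$ and $n$. Given $m\ge1$, we set
\[
T=2^{m+1},\qquad\Theta=2^{m^{2/3}},\qquad R=m^\kappa,
\]
where $\kappa=\kappa(\beta)>0$ is fixed in the proof of Lemma \ref{L2}. We assume $n\ge M/\kappa$. The notation $A\lessapprox B$ means that $A\le C\Theta^CB$ for some $C$ independent of $m$.

We often use that $\lambda'(r)\approx\jp r^{1/2}$ and $\lambda(r)\omega(r)^2\approx\jp r^{3/2}$. The norm of $\HH^j$ is equivalent to $\|\omega(|D|)(\jp D^{3/2}+|\Omega|)^jU\|_{L^2}$, so these norms, and the corresponding variations, interpolate.

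\begin{lemma}\label{transf}
Let $I\subset I_m$, and extend $g\in V^2(X)$ by zero outside $I$. Then
\[
g(t)=\int e^{it\tau}\mathsf G(\tau)\,d\tau+g^h(t),\qquad \int\|\mathsf G\|_Xd\tau\lesssim m\|g\|_{V^2(X)},\qquad\|g^h\|_{L^2_tX}\lesssim T^{-50}\|g\|_{V^2(X)}.
\]
\end{lemma}

\begin{proof}
Assume $\|g\|_{V^2(X)}=1$. The definition gives $\int\|g(t+s)-g(t)\|^2dt\lesssim|s|$ and $\int\|g\|^2dt\le T$. So the time Fourier transform of $g$ has $L^2$ norm $\lesssim\min(\mu^{-1/2},T^{1/2})$ on $\{|\tau|\ge\mu\}$. We cut it at $|\tau|=T^{100}$ and apply the Cauchy--Schwarz inequality on dyadic blocks.
\end{proof}

\begin{lemma}\label{strich}
If $I\subset I_m$ then $\|P_Ne^{-it\Lambda}g(t)\|_{L^2(I;L^\infty)}\lesssim m^{2}N\jp N\|P_Ng\|_{V^2(\HH^1)}$.
\end{lemma}

\begin{proof}
We argue as in \cite{KSS}. Assume first that $g$ is independent of $t$ and has frequency $\approx N$, and let $u=e^{-it\Lambda}g$. Since $\lambda'\gtrsim1$, Plancherel's theorem in $t$ and the Agmon--Hörmander trace estimate \cite{AH} give $\int_\R\int_{|x|\le\varrho}|u|^2dx\,dt\lesssim\varrho\|g\|_{L^2}^2$. For $\varrho\ge1/N$, Sobolev embedding in polar coordinates gives
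\[
\sup_{|x|\approx\varrho}|u|^2\lesssim\frac N\varrho\sum_{j,b\le1}\|(N^{-1}\nabla)^j\Omega^bu\|^2_{L^2(|x|\approx\varrho)}.
\]
For $|x|\le1/N$ we use instead $|u|^2\lesssim N^2\sum_{j\le2}\|(N^{-1}\nabla)^ju\|^2_{L^2(|x|\le2/N)}$. Each of these regions contributes at most $CN(\|g\|_{L^2}+\|\Omega g\|_{L^2})^2$ to $\int_I\|u\|_{L^\infty}^2dt$. So does the whole region $|x|\ge\max(T,1/N)$, since $|I|\le T$. There are $O(\log(2+NT))$ regions, which gives the bound with $m$ in place of $m^2$. The general case follows from Lemma \ref{transf}, using Bernstein's inequality for $g^h$.
\end{proof}

\section{The nonlinearity and its strongly semilinear structure}\label{S3}

\subsection{The cubic Hamiltonian}
The cubic part of \eqref{Ham} is $\frac12\int h\,(|\nabla\psi|^2-(G(0)\psi)^2)\,dx$, see \cite{CS}. Let $W^+=W$ and $W^-=\overline W$. Then $H_3(W_1,W_2,W_3)$ is a constant multiple of the sum over $\iota_j\in\{\pm\}$ of
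\begin{equation}\label{H3}
\int_{\xi_1+\xi_2+\xi_3=0}\mm\prod_{j=1}^3\widehat{W_j^{\iota_j}}(\xi_j),\qquad \mm=\sum_{\mathrm{cyclic}}\iota_2\iota_3\frac{\xi_2\cdot\xi_3+q_2^2q_3^2}{p_1q_2q_3}.
\end{equation}
Here $r_j=|\xi_j|$, $p_j=p(r_j)$ and $q_j=q(r_j)$. The associated phase is $\Phi=\sum_j\iota_j\lambda(r_j)$.

We localize all symbols smoothly to $r_j\approx N_j$, and set $K=\max N_j$ and $\underline N=\min N_j$. The norm $\|\cdot\|_{S^\infty}$ is the $L^1$ norm of the inverse Fourier transform in $(\xi_1,\xi_3)$. It bounds the corresponding trilinear form on $L^\infty\times L^2\times L^2$, and the corresponding bilinear operator on $L^\infty\times L^\infty$.

By Lemma \ref{coll} there is exactly one collinear configuration with three equal group speeds, namely $(\gamma_e,\gamma_e,2\gamma_e)$ and its permutations. The phase $\Phi$ does not vanish there. We call it the \emph{exceptional triple}.

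\begin{lemma}\label{depl}
We can write $\mm=\mm_1\Phi+\mm_2$, where
\[
N_1\jp K\|\mm_1\|_{S^\infty}+\jp K^{1/2}\|\mm_1\Phi\|_{S^\infty}+\jp K\|\mm_2\|_{S^\infty}\lesssim\jp{N_1}^{C_0}.
\]
The symbol $\mm_2$ vanishes in a fixed neighborhood of the exceptional triple, and each of its derivatives is bounded by a power of $K+1/\underline N$.
\end{lemma}

\begin{proof}
Assume first that $K\le C\jp{N_1}$, where $C$ is large. The symbol $\mm$ is a sum of products of the functions $\xi_j/q_j$, $q_j$ and $1/p_j$, so $\|\mm\|_{S^\infty}\lesssim\jp{N_1}^{C_0}$. We take $\mm_1=\chi_e\mm/\Phi$ and $\mm_2=(1-\chi_e)\mm$, where $\chi_e$ is a cutoff near the exceptional triple.

Otherwise $N_2\approx N_3\approx K\gg\jp{N_1}$. We write $O(K^{-s})$ for a symbol whose derivatives $\partial_{\xi_1}^\alpha\partial_{\xi_3}^{\alpha'}$, of order at most $20$, are bounded by $C\jp{N_1}^{C_0}K^{-s-|\alpha'|}N_1^{-|\alpha|}$. We have
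\[
2(\xi_2\cdot\xi_3+r_2r_3)=r_1^2-(r_2-r_3)^2,
\]
and $q_j^2-r_j$ is exponentially small for $j=2,3$. So the term displayed in \eqref{H3} is $O(K^{-1})$. The other two terms are $O(K^{-1/2})$.

If $\iota_2=\iota_3$ then $|\Phi|\approx K^{3/2}$, and we take $\mm_1=\mm/\Phi$ and $\mm_2=0$. If $\iota_2=-\iota_3$ then the other two terms add up to
\[
\frac{\iota_1\iota_3}{q_1}\Big[\frac{\xi_1\cdot\xi_3+q_1^2q_3^2}{p_2q_3}-\frac{\xi_1\cdot\xi_2+q_1^2q_2^2}{p_3q_2}\Big]=\frac{\iota_1\iota_3(r_2^2-r_3^2)}{q_1\lambda(r_3)}+O(K^{-3/2}),
\]
because $\xi_1\cdot(\xi_3-\xi_2)=r_2^2-r_3^2$. Moreover,
\[
r_2^2-r_3^2=\iota_3\mathfrak q\,(\Phi-\iota_1\lambda(r_1)),\qquad\mathfrak q:=\frac{r_2^2-r_3^2}{\lambda(r_3)-\lambda(r_2)}=O(K^{1/2}).
\]
We take $\mm_1=\iota_1\mathfrak q/(q_1\lambda(r_3))=N_1^{-1}O(K^{-1})$. Then $\mm_2=-p_1\mathfrak q/\lambda(r_3)+O(K^{-1})=O(K^{-1})$, and $\mm_1\Phi=\mm-\mm_2=O(K^{-1/2})$.
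\end{proof}

\subsection{High order derivatives}

\begin{lemma}\label{prod}
For $s\ge0$, with $\delta_{il}$ the Kronecker symbol,
\[
\|F_k(W_1,\dots,W_{k-1})\|_{H^s}\le C_s^k\sum_i\min_l\Big\{\|\jp D^{s\delta_{il}}W_l\|_{L^2}\prod_{l'\ne l}\|\jp D^{s\delta_{il'}}W_{l'}\|_{\BB^0}\Big\}.
\]
\end{lemma}

\begin{proof}
For $s=0$ this is \eqref{Hk}. For $s>0$, group the frequencies $\le1$ into one block and split according to the input $i$ that has the largest frequency $N$. By translation invariance the output has frequency $\lesssim kN$. By \eqref{Hk}, its $L^2$ norm is at most $C^kN^{-s}c_N$ times the product in braces, for any choice of $l$, where $\sum c_N^2\lesssim1$. Since $s>0$, these pieces can be summed in $H^s$.
\end{proof}

By rotation invariance, $\Omega$ acts on $F_k$ according to the Leibniz rule. We note that if $j+C_0\le n$, then
\begin{equation}\label{Ninf}
\sup_NN^{-1}\|P_N\NN\|_{\BB^j}\lesssim\|U\|_{\BB^{j+C_0}}^2 .
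\end{equation}
Indeed, the factor $N$ comes from $\Lambda$. For $k=3$ we use the bound $\|\mm\|_{S^\infty}\lesssim\jp K^{C_0}$. For $k\ge4$ we use Lemma \ref{prod}, \eqref{B1} and Bernstein's inequality.

Let $n_0=\lceil(n+1)/2\rceil$, $n_1=\lfloor2n/3\rfloor$, and $\bb=\bb(t)=\|U(t)\|_{\BB^{n_1}}\lesssim\e_1$. We say that $W$ \emph{has order} $c\le n$ if $\|W\|_{H^{3(n-c)/2}}\lesssim\e_1$ and, in case $c\le n_0$, also $\|\jp D^{3(n_0-c)/2}W\|_{\BB^0}\lesssim\bb$. Assume that the functions $W_l$ have orders $c_l$, that $s\ge0$, and that
\begin{equation}\label{adm}
s+\sum_lc_l\le n+1,\qquad s+\max_lc_l\le n .
\end{equation}
After $s$ is added to one of the numbers $c_l$, at most one of them exceeds $n_0$. Lemma \ref{prod} therefore gives
\begin{equation}\label{Fk}
\|F_k(W_1,\dots,W_{k-1})\|_{H^{3s/2}}\le C^k\e_1\bb^{k-2}.
\end{equation}

\begin{lemma}\label{time}
For $a+b\le n$ let
\[
W_{a,b}=\partial_t^a\Omega^bU,\qquad U_{a,b}=(-i\Lambda)^a\Omega^bU,\qquad\mathcal R_{a,b}=W_{a,b}-U_{a,b}.
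\]
Then $W_{a,b}$, $U_{a,b}$ and $\bb^{-1}\mathcal R_{a,b}$ have order $a+b$.
\end{lemma}

\begin{proof}
The claim is clear for $U_{a,b}$. Let $c=a+b$. We argue by induction on $a$, using
\[
\mathcal R_{a,b}=\sum_{a'<a}(-i\Lambda)^{a-1-a'}\partial_t^{a'}\Omega^b\NN .
\]
The Leibniz rule and \eqref{Fk} give $\|\mathcal R_{a,b}\|_{H^{3(n-c)/2}}\lesssim\e_1\bb$. By Sobolev embedding it follows that $\|\jp D^{3(n_1-c)/2}W_{a,b}\|_{\BB^0}\lesssim\bb$ if $c\le n_1$. In particular $W_{a,b}$ has order $c$.

It remains to show that $\|\jp D^{3(n_0-c)/2}\mathcal R_{a,b}\|_{\BB^0}\lesssim\bb^2$ if $c\le n_0$. For the terms with $k\ge4$ this follows from \eqref{Fk} and Sobolev embedding. For $k=3$ it follows from the bound $\|\mm\|_{S^\infty}\lesssim\jp K^{C_0}$ and the pointwise bounds on the inputs just proved, because $n_1\ge n_0+C_0$.
\end{proof}

\section{Trilinear estimates and the main $L^2$ lemma}\label{S4}

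In this section $I\subset I_m$, and we let
\[
\|w\|_Y:=\sup_I\|w(t)\|_{\HH^0}+[\jp D^{-3/4}e^{it\Lambda}w]_{I,\HH^0}.
\]
We call a time-independent profile $g$ \emph{regular} if $|\partial^\alpha\widehat g|\lessapprox\e_1$ for every $\alpha$, and
\[
\mathrm{supp}\,\widehat g\subset\{\Theta^{-5}\le|\xi|\le2R,\ \big||\xi|-\gamma_0\big|\ge\Theta^{-5}\}.
\]
This class is preserved by $\Omega$, $\Lambda$, $\jp D$ and $P_N$. On this support, the Hessian determinant $\lambda''\lambda'/r$ of $\lambda(|\xi|)$ has absolute value $\gtrapprox1$, by Lemma \ref{convex}. The constants in the method of stationary phase are polynomial in the bounds on the phase and on the amplitude. Thus regular profiles satisfy
\begin{equation}\label{decay}
\|e^{-it\Lambda}g\|_{L^\infty}\lessapprox\e_1T^{-1},\qquad t\in[T/4,2T].
\end{equation}

Let $\cc=\cc(N_1,N_2,N_3)$ be equal to $m^{C_0}$ if all the $N_j$ are in $[T^{-10},T^{10}]$, and to $T^2\jp K^{-1/2}\min(1,\underline N)$ otherwise. The two largest frequencies in a nontrivial interaction are comparable, so the sum of $\cc$ over these interactions satisfies
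\begin{equation}\label{csum}
\sum\cc(N_1,N_2,N_3)\lesssim m^{C_0}.
\end{equation}

\begin{proposition}\label{PT}
Let $u=e^{-it\Lambda}g_1$, $w=e^{-it\Lambda}g_2$ and $w'=e^{-it\Lambda}g_3$ have frequencies $\approx N_1,N_2,N_3$. Let $\TT=\int_IH_3(u,w,w')\,dt$.

(i) We have
\[
|\TT|\lesssim\cc\,\jp{N_1}^{C_0}\big\{\|g_1\|_{V^2(\HH^1)}+N_1^{-1}\|(\partial_t+i\Lambda)u\|_{L^1L^\infty}\big\}\|w\|_Y\|w'\|_Y .
\]

(ii) If $g_1$ is regular and $m$ is large, then $|\TT|\lesssim\cc\,\e_1\Theta^{-1}\|w\|_Y\|w'\|_Y$.
\end{proposition}

The rest of the section contains the proof. Lemma \ref{depl} and the Cauchy--Schwarz inequality give
\[
|\TT|\lesssim T\jp{N_1}^{C_0}\jp K^{-1/2}\min(1,\underline N)\prod_j\sup_I\|g_j\|_{L^2}.
\]
This proves both claims unless all the $N_j$ are in $[T^{-10},T^{10}]$, which we assume from now on. We fix the signs $\iota_j$ and write $\TT=\TT_1+\TT_2$, according to the decomposition $\mm=\mm_1\Phi+\mm_2$. We drop the complex conjugates from the notation. Notice that
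\begin{equation}\label{VY}
\|g_2\|_{V^2(\HH^0)}\lesssim\jp K^{3/4}\|w\|_Y,\qquad\|g_3\|_{V^2(\HH^0)}\lesssim\jp K^{3/4}\|w'\|_Y.
\end{equation}

\subsection{Integration by parts in time}

\begin{lemma}\label{ibp}
We have
\[
|\TT_1|\lesssim\jp{N_1}^{C_0}N_1^{-1}\big(\|u\|_{L^2L^\infty}+\|(\partial_t+i\Lambda)u\|_{L^1L^\infty}\big)\|w\|_Y\|w'\|_Y .
\]
\end{lemma}

\begin{proof}
Let $\mathcal C(t)$, $\mathcal M(t)$ and $\mathcal E(t)$ be the bilinear forms on $L^2\times L^2$ whose kernels in the variables $(\xi_2,\xi_3)$ are $e^{-it\Phi}$ times
\[
\mm_1\widehat{g_1}(\xi_1,t),\qquad\mm_1\Phi\,\widehat{g_1}(\xi_1,t),\qquad\mm_1\partial_t\widehat{g_1}(\xi_1,t).
\]
Then $\TT_1=\int_I\mathcal M[g_2,g_3]\,dt$ and $\mathcal M=i(\mathcal C'-\mathcal E)$. Let $\mu=\jp K^{1/2}$ and
\[
A=\mu^{1/2}\|\mathcal C\|_{L^2_t}+\mu^{-1/2}\|\mathcal M\|_{L^2_t}+\|\mathcal E\|_{L^1_t}.
\]
By Lemma \ref{depl},
\[
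A\lesssim\jp K^{-3/4}\jp{N_1}^{C_0}N_1^{-1}\big(\|u\|_{L^2L^\infty}+\|(\partial_t+i\Lambda)u\|_{L^1L^\infty}\big).
\]
In view of \eqref{VY}, it suffices to show that
\begin{equation}\label{abel}
|\TT_1|\lesssim A\big(\|g_2\|_{V^2(L^2)}\|g_3\|_{L^\infty L^2}+\|g_2\|_{L^\infty L^2}\|g_3\|_{V^2(L^2)}\big).
\end{equation}

This is clear if $|I|\le1/\mu$. Otherwise we divide $I$ into intervals $J_k=[t_k,t_{k+1}]$ of length $\approx1/\mu$, and replace $g_2,g_3$ on $J_k$ by their values at $t_k$. The numbers $\int_{J_k}\|\mathcal M\|$ have $\ell^2$ norm $\lesssim A$, so the error satisfies \eqref{abel}. The contribution of $\mathcal E$ is also acceptable. We are left with
\[
\sum_k(\mathcal C(t_{k+1})-\mathcal C(t_k))[g_2(t_k),g_3(t_k)].
\]
At both ends of $J_k$ we have $\|\mathcal C\|\lesssim\int_{J_k}(\mu\|\mathcal C\|+\|\mathcal M\|+\|\mathcal E\|)$. Hence $\sum_k\|\mathcal C(t_k)\|^2\lesssim A^2$, and \eqref{abel} follows by summation by parts.
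\end{proof}

By Lemma \ref{strich} in case (i), and by \eqref{decay} in case (ii), the term $\TT_1$ satisfies the bounds in Proposition \ref{PT}.

\subsection{General profiles}
We use the side lengths $r_j$ of the frequency triangle as variables. Order them as $r_a\le r_b\le r_c$, and let $\ell=r_a+r_b-r_c\ge0$. We treat the six orderings separately.

Let $\Delta$ be the area of the triangle. The measure on $\{\xi_1+\xi_2+\xi_3=0\}$ is $r_1r_2r_3(2\Delta)^{-1}dr\,d\theta$ for each orientation, where $\theta$ is the angle of a common rotation. Heron's formula gives $\Delta\approx r_c(r_a\ell)^{1/2}$. Let
\[
G_1(r)=r^{1/2}\sup_\theta|\widehat{g_1}(r,\theta)|,\qquad G_j(r)=r^{1/2}\|\widehat{g_j}(r,\cdot)\|_{L^2_\theta}\quad(j=2,3).
\]
Then $\|G_1\|_{L^2}\lesssim\|g_1\|_{L^2}+\|\Omega g_1\|_{L^2}$ and $\|G_j\|_{L^2}\lesssim\|g_j\|_{L^2}$. For any function $\mathsf k\ge0$ we obtain
\begin{equation}\label{polar}
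\int_{\xi_1+\xi_2+\xi_3=0}\mathsf k(r_1,r_2,r_3)\prod_j|\widehat{g_j}(\xi_j)|\lesssim\int\mathsf k\,\ell^{-1/2}G_1G_2G_3\,dr_1dr_2dr_3 .
\end{equation}

Let $S_L$ be the set of triples with $r_j\approx N_j$ and $\ell\in[L,2L]$ that lie outside the neighborhood of the exceptional triple in Lemma \ref{depl}. Let $v_j=\lambda'(r_j)$, $\varpi=\prod_j\min(1,N_j)$, and $L_0=c_0\underline N\varpi$ with $c_0$ small. If $L\le L_0$ then, by Lemma \ref{transv}, $S_L$ is covered by three sets $S_L^{ij}$ on which
\[
|v_i-v_j|\gtrsim\varpi\jp K^{1/2},\qquad v_k\gtrsim\jp K^{1/2},\qquad\{i,j,k\}=\{1,2,3\}.
\]
We claim that for any $\mathsf a\ge0$, any $\tau\in\R$ and any fixed $r_k$,
\begin{equation}\label{fiber}
\int_{S^{ij}_L}\mathsf a(\Phi-\tau)\,dr_i\,dr_j\lesssim L\varpi^{-1}\jp K^{-1/2}\|\mathsf a\|_{L^1}.
\end{equation}
Indeed, use $(r_i,\ell)$ as variables. For fixed $\ell$ we have $|\partial_{r_i}\Phi|=|v_i\pm v_j|\ge|v_i-v_j|$. The functions $r_i\mapsto\Phi$ form a family that is definable in the real exponential field, which is o-minimal \cite{Wi}. So the number of their intervals of monotonicity is uniformly bounded, and \eqref{fiber} follows.

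\begin{lemma}\label{tri}
Let $\chi\in C_c^\infty(\R)$ be fixed, and let the $g_j$ be independent of $t$. Then, uniformly in $\tau\in\R$,
\[
\Big|\int\chi(t/T)\int\mm_2\,e^{-it(\Phi-\tau)}\prod_j\widehat{g_j}(\xi_j)\,dt\Big|\lesssim m\jp{N_1}^{C_0}\jp K^{-3/2}\|g_1\|_{\HH^1}\|g_2\|_{\HH^0}\|g_3\|_{\HH^0}.
\]
\end{lemma}

\begin{proof}
Let $\mathsf a(s)=T|\widehat\chi(Ts)|$, so that $\|\mathsf a\|_{L^1}\lesssim1$ and $\mathsf a\lesssim T$. We have $\varpi^{-1/2}\approx\prod_j\omega(N_j)$. By Lemma \ref{depl} and \eqref{polar}, it suffices to prove
\begin{equation}\label{triL}
L^{-1/2}\int_{S_L}\mathsf a(\Phi-\tau)G_1G_2G_3\,dr\lesssim\varpi^{-1/2}\jp K^{-1/2}\prod_j\|G_j\|_{L^2}
\end{equation}
for the $O(m)$ dyadic values $L\ge T^{-100}$. Indeed, by Young's inequality at fixed $\ell$, the region $\ell\le T^{-100}$ contributes at most $CT^{-49}\underline N^{1/2}\prod_j\|G_j\|_{L^2}$.

For any set $S$ and $\{i,j,k\}=\{1,2,3\}$, the Cauchy--Schwarz inequality gives
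\[
\int_S\mathsf a\,G_1G_2G_3\,dr\le\Big(\sup_{r_i,r_j}\int_S\mathsf a\,dr_k\Big)^{1/2}\Big(\sup_{r_k}\int_S\mathsf a\,dr_i\,dr_j\Big)^{1/2}\prod\|G_j\|_{L^2}.
\]
If $L\le L_0$ we take $S=S^{ij}_L$. The first supremum is $\lesssim\jp K^{-1/2}$, and the second is bounded by \eqref{fiber}. If $L\ge L_0$ we take $S=S_L$ and $k=c$. The first supremum is again $\lesssim\jp K^{-1/2}$. Integrating first in $r_b$, we see that the second is $\lesssim\underline N\jp K^{-1/2}\lesssim L\varpi^{-1}\jp K^{-1/2}$. In both cases \eqref{triL} follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PT} (i)]
We extend the $g_j$ by zero, insert a cutoff $\chi(t/T)$ equal to $1$ on $I$, and apply Lemma \ref{transf} to each $g_j$. The terms containing some $g_j^h$ are negligible, since $K\le T^{10}$. By Lemma \ref{tri},
\[
|\TT_2|\lesssim m^4\jp{N_1}^{C_0}\jp K^{-3/2}\|g_1\|_{V^2(\HH^1)}\|g_2\|_{V^2(\HH^0)}\|g_3\|_{V^2(\HH^0)}.
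\]
The factor $\jp K^{-3/2}$ cancels the losses in \eqref{VY}.
\end{proof}

\subsection{Regular profiles}
The next lemma replaces the main $L^2$ lemma of \cite{DIPP}. Its gain is much smaller, but it allows $\Upsilon$ to vanish to high order. We write $\xi=\xi_2$, $\eta=\xi_3$ and $\xi_1=-\xi-\eta$.

\begin{lemma}\label{L2}
Let $\chi\in C^\infty_c([1/4,2])$. Let $\mathfrak a(\xi,\eta)$ be supported where $r_j\approx N_j$ and $r_1\le2R$, outside the neighborhood of the exceptional triple. Assume that $K+1/\underline N\lessapprox1$, and that $\chi$, $\mathfrak a$ and each of their derivatives are $\lessapprox1$. Then, for large $m$, the operator with kernel
\[
\mathfrak a(\xi,\eta)\int\chi(t/T)e^{-it\Phi(\xi,\eta)}dt
\]
has norm $\lessapprox\exp(-c\,m^{5/6})$ on $L^2(\R^2)$, for some $c>0$.
\end{lemma}

\begin{proof}
Let $\sigma=T^{-\kappa_0}$, where $\kappa_0$ is a small absolute constant. Let $\varphi$ be a cutoff equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. We use the function $\widetilde\Upsilon=\pm4r_1^3r_2r_3\Upsilon$ of section \ref{S9}, which depends only on $(r_1,r_2,r_3)$. The part of the kernel with the factor $1-\varphi(\Phi/\sigma^2)$ is $\lessapprox T^{-1}$, by integration by parts in $t$. We split the rest into two parts.

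\textbf{Step 1.} Consider the amplitude $\mathfrak a'=\mathfrak a\,\varphi(\Phi/\sigma^2)(1-\varphi(\widetilde\Upsilon/\sigma))$. We add a variable on each side, as is customary for generalized Radon transforms (see \cite[Chapter XI]{St}). Take $\zeta\in C_c^\infty((1,2))$ with $\int\zeta(x_0)\,dx_0/x_0=1$. Then our kernel is
\[
T\iint e^{-iTx_0y_0\Phi(\xi,\eta)}\zeta(x_0)\chi(x_0y_0)\,\mathfrak a'(\xi,\eta)\,dx_0\,dy_0 .
\]
The mixed Hessian of $x_0y_0\Phi$ in the variables $(x_0,\xi)$ and $(y_0,\eta)$ has determinant
\[
(x_0y_0)^2\big(\Phi\det\nabla^2_{\xi,\eta}\Phi-\Upsilon\big).
\]
Its absolute value is $\gtrapprox\sigma$ on the support of the amplitude.

By Hörmander's theorem \cite{Ho}, an operator on $L^2(\R^3)$ with kernel $e^{iT\Psi}\mathfrak b$ has norm $\lesssim T^{-3/2}$ if this determinant does not vanish on the support of $\mathfrak b$. The constant is polynomial in the inverse of the determinant, the size of the support, and finitely many derivatives of $\Psi$ and $\mathfrak b$. This is seen by cutting the support into balls of polynomially small radius before applying the $TT^*$ argument. So this part has norm $\lessapprox T^{-1/2}\sigma^{-C_0}\le T^{-1/4}$, if $\kappa_0$ is small.

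\textbf{Step 2.} It remains to consider the set $S=\{|\Phi|\le2\sigma^2,\ |\widetilde\Upsilon|\le2\sigma\}$. Let $\mathsf a(s)=T|\widehat\chi(Ts)|$, so that $\|\mathsf a\|_{L^1}\lessapprox1$. We apply \eqref{polar} with $G_1\lessapprox1$. The region $\ell\le T^{-100}$ is negligible, as before.

Fix $L\ge T^{-100}$. We can cover $S_L$ by two sets $S'$ and $S''$ such that
\[
\sup_{r_3}\int_{S'}\mathsf a(\Phi)\,dr_1dr_2+\sup_{r_2}\int_{S''}\mathsf a(\Phi)\,dr_1dr_3\lessapprox L .
\]
This is trivial if $L\ge L_0\gtrapprox1$. If $L\le L_0$, then at each point one of the numbers $|v_1-v_2|$ and $|v_1-v_3|$ is $\gtrapprox1$, and the proof of \eqref{fiber} applies.

At a point of $S$, we can change $r_3$ by $O(\sigma^2)$ so that $\Phi=0$, and then $|\widetilde\Upsilon|\le3\sigma$. By Lemma \ref{sub}, for fixed $r_2$ this confines $r_1$ to a set of measure at most $R^{C_1}(\sigma^{1/2})^{R^{-C_1}}$, where $C_1=C_1(\beta)$. We now fix $\kappa=1/(6C_1)$, so that $R^{C_1}=m^{1/6}$. Integrating first in $r_3$, we get
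\[
\sup_{r_2}\int_S\mathsf a(\Phi)\,dr_1dr_3\lessapprox\exp(-2c\,m^{5/6}).
\]
By the Cauchy--Schwarz inequality,
\[
L^{-1/2}\int_{S\cap S'}\mathsf a(\Phi)G_2G_3\,dr\lessapprox\exp(-c\,m^{5/6})\|G_2\|_{L^2}\|G_3\|_{L^2}.
\]
The set $S''$ is treated by exchanging the indices $2$ and $3$. We conclude by summing over the $O(m)$ values of $L$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PT} (ii)]
Assume that $\|w\|_Y=\|w'\|_Y=1$, and let $A$ be a large constant. By \eqref{decay} and Lemma \ref{depl},
\[
|\TT_2|\lessapprox\e_1\jp K^{-1}\min(1,N_2,N_3)^{1/2}.
\]
This suffices unless $K+1/\underline N\le\Theta^A$, which we now assume. In particular $\|g_2\|_{V^2(L^2)}+\|g_3\|_{V^2(L^2)}\lessapprox1$.

Let $P$ be a large power of $\Theta$. Divide $I$ into at most $P$ intervals $J_k$ of length $\lesssim T/P$, and freeze $g_2$ and $g_3$ on each of them. By \eqref{decay} and the Cauchy--Schwarz inequality, the error is $\lessapprox\e_1P^{-1/2}$. Next replace $\mathbf 1_{J_k}$ by a smooth function $\chi_k(t/T)$, with an error of at most $T/P^2$ in $L^1$. The total error is then $\lessapprox\e_1P^{-1}$. The implicit powers of $\Theta$ in these two bounds do not depend on $P$, so both errors are acceptable if $P$ is large enough.

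Each of the remaining terms is $\lessapprox\e_1\exp(-c\,m^{5/6})$, by Lemma \ref{L2} with $\mathfrak a=\e_1^{-1}\mm_2\widehat{g_1}$. Since $m^{5/6}\gg m^{2/3}$, this beats any power of $\Theta$.
\end{proof}

\section{Decomposition of the profile}\label{S5}

We now return to the solution $U$. For $0\le j\le n-1$ let
\[
\delta_j:=\e_1\,m^{-\frac23(M-1)(1-\frac j{n-1})}.
\]

\begin{lemma}\label{dec}
On $I_m$ we can write $f=f^s+f^r$, where $f^s$ is regular and $\|f^r\|_{V^2(\HH^j)}\lesssim\delta_j$ for $0\le j\le n-1$. If $m$ is bounded we may take $f^s=0$.
\end{lemma}

\begin{proof}
The last claim is clear, so assume that $m$ is large. By \eqref{B1} and interpolation, it suffices to find a regular profile with $\|f^s\|_{\HH^n}\lesssim\e_1$ and $\|f-f^s\|_{V^2(\HH^0)}\lesssim\delta_0$. By \eqref{B2},
\[
\|f-f(\Theta)\|_{V^2(\HH^0)}\lesssim\e_1\sum_{m'\ge m^{2/3}-1}(m')^{-M}\lesssim\delta_0 .
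\]
It remains to approximate $f(\Theta)=U_0+\int_0^\Theta e^{it\Lambda}\NN\,dt$.

Let $Z=P_N\sum_kF_k(U,\dots,U)$. Testing against bounded functions and using \eqref{Hk}, we get $\|Z\|_{L^1}+\|\Omega Z\|_{L^1}\lesssim\jp N^2\e_1^2$. Integration along rays gives $|x||Z(x)|\lesssim\|\nabla Z\|_{L^1}+\|\nabla\Omega Z\|_{L^1}$. Therefore
\begin{equation}\label{Z}
\|\widehat Z\|_{L^\infty}+\|\jp x^{1/2}Z\|_{L^2}\lesssim\jp N^3\e_1^2 .
\end{equation}

Let $\vartheta(\xi)$ be a smooth radial cutoff that removes the three regions
\[
|\xi|\lesssim\Theta^{-4},\qquad\big||\xi|-\gamma_0\big|\lesssim\Theta^{-4},\qquad|\xi|\ge R .
\]
The last region contributes $O(\e_1R^{-n})=O(\e_1m^{-M})$ to the $\HH^0$ norm of $f(\Theta)$. We have $\|\widehat{U_0}\|_{L^8}\lesssim\e$ by \eqref{data}. For bounded $\xi$, \eqref{Z} gives $|\widehat f(\xi,\Theta)-\widehat{U_0}(\xi)|\lesssim\e_1^2\Theta|\xi|$. So the first two regions contribute $O(\e_1\Theta^{-1})$.

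The multipliers $\vartheta$ and $\vartheta\lambda e^{it\lambda}$, $t\le\Theta$, have Lipschitz norm $\lessapprox1$. Thus \eqref{data} and \eqref{Z} also give $\|\jp x^{1/2}\vartheta(D)f(\Theta)\|_{L^2}\lessapprox\e_1$. We set
\[
f^s=\chi(x/\Theta^A)\,\vartheta(D)f(\Theta),
\]
where $\chi$ is radial, $\chi(0)=1$, $\widehat\chi\in C_c^\infty$, and $A$ is large. This profile is regular, and $\|f^s-\vartheta(D)f(\Theta)\|_{\HH^0}\lesssim\e_1\Theta^{-1}$. Multiplication by $\chi(x/\Theta^A)$ commutes with $\Omega$ and moves frequencies by $O(\Theta^{-A})$, so $\|f^s\|_{\HH^n}\lesssim\e_1$.
\end{proof}

Let $U^s=e^{-it\Lambda}f^s$ and $U^r=e^{-it\Lambda}f^r$, so that $(\partial_t+i\Lambda)U^r=\NN$. Lemma \ref{strich} and \eqref{decay} give
\begin{equation}\label{L2Linf}
\|U\|_{L^2(I_m;\BB^j)}\lesssim m^{C_0}\delta_{j+C_0},\qquad j\le 3n/4 .
\end{equation}
Since $M$ and $n$ are large, we have $\delta_{n_1+C_0}\le\e_1m^{-M/5}$. In particular
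\begin{equation}\label{bint}
\int_{I_m}\bb^2dt\lesssim\e_1^2m^{-2}.
\end{equation}

Assume that $a+b\le j\le n_1$, and that $w$ and $w'$ have frequencies $\approx N_2$ and $\approx N_3$. By Proposition \ref{PT}, \eqref{Ninf} and \eqref{L2Linf}, we have for $\bullet\in\{r,s\}$
\begin{equation}\label{dyad}
\jp{N_1}^{3(j-a-b)/2}\Big|\int_IH_3\big(P_{N_1}(-i\Lambda)^a\Omega^bU^\bullet,w,w'\big)dt\Big|\lesssim\cc\,\delta^\bullet\|w\|_Y\|w'\|_Y,
\end{equation}
where $\delta^r=m^{C_0}\delta_{j+C_0}$ and $\delta^s=\e_1\Theta^{-1}$.

\begin{corollary}\label{cor}
Assume that $c_1=a_1+b_1$, $c_2=a_2+b_2$ and $s\ge0$ satisfy \eqref{adm}. Then, for any $I\subset I_m$,
\[
\Big|\int_IH_3\big(U_{a_1,b_1},U_{a_2,b_2},\jp D^{3s/2}w'\big)dt\Big|\lesssim\e_1^2m^{-2}\|w'\|_Y .
\]
\end{corollary}

\begin{proof}
Decompose the three functions dyadically. The frequency of $w'$ is at most a constant times the larger of the other two. So we may move the $3s/2$ derivatives to the corresponding factor, whose order increases by $s$. By \eqref{adm}, both orders are then at most $n$, and one of them is at most $n_0$. We apply \eqref{dyad} to this factor, with $j=n_0$. The other factor has $Y$ norm $\lesssim\e_1$, by \eqref{B1}. Finally we sum, using \eqref{csum}.
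\end{proof}

\section{Energy estimates: proof of Proposition \ref{PE}}\label{S6}

\textbf{Step 1: the energy.} Let
\[
E(t)=\sum_{a+b=n}\big(H''(U)W_{a,b},W_{a,b}\big)+\sum_{b\le n}\|P_{\le1}\Omega^bU\|_{\HH^0}^2 .
\]
By \eqref{Hk} and Lemma \ref{time}, we have $E\lesssim\|U\|_{\HH^n}^2+\e_1^3$ and $\|U\|_{\HH^n}^2\lesssim E+\e_1^3$. So it suffices to show that the increment of $E$ on any interval $I\subset I_m$ is $O(\e_1^3m^{-2})$.

Let $W=W_{a,b}$ with $a+b=n$. Differentiating \eqref{eq}, we obtain
\[
\partial_tW=-i\Lambda\big(H''(U)W+\mathcal S\big).
\]
Here $\mathcal S$ is a sum of terms $F_k(W_{a_1,b_1},\dots,W_{a_{k-1},b_{k-1}})$, in which the orders $a_l+b_l$ add up to $n$ and are all at most $n-1$. Since $i\Lambda$ is skew-symmetric, the highest order term cancels exactly:
\[
\frac d{dt}\big(H''(U)W,W\big)=\big(\partial_t[H''(U)]W,W\big)-2\big(H''(U)W,i\Lambda\mathcal S\big).
\]
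Condition \eqref{adm} holds for the terms of $\mathcal S$ with $s=1$. By \eqref{Fk} and \eqref{Hk}, all the terms of degree at least four on the right-hand side add up to $O(\e_1^2\bb^2)$. The cubic terms are multiples of
\[
H_3(W_{1,0},W,W)\qquad\text{and}\qquad H_3(W_{a_1,b_1},W_{a_2,b_2},i\Lambda W).
\]
By Lemma \ref{time} and \eqref{Fk}, we can replace each $W_{a',b'}$ in these terms by $U_{a',b'}$, with another error $O(\e_1^2\bb^2)$. These errors are acceptable by \eqref{bint}.

We now apply Corollary \ref{cor}. For the first term we take $s=0$ and $w'=U_{a,b}$. For the second we take $s=1$ and $w'=i\Lambda\jp D^{-3/2}U_{a,b}$. In both cases $\|w'\|_Y\lesssim\e_1$, by \eqref{B1}, so the time integrals are $O(\e_1^3m^{-2})$.

For the low frequency part of $E$ we have
\[
\frac d{dt}\|P_{\le1}\Omega^bU\|^2_{\HH^0}=\sum_k\big(\Omega^bF_k(U,\dots,U),w'\big),\qquad w'=2i\Lambda\,\omega(|D|)^2P_{\le1}^2\Omega^bU .
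\]
The function $\lambda\omega^2$ is bounded at low frequencies, so $\|w'\|_Y\lesssim\e_1$. We use Corollary \ref{cor} for $k=3$, and \eqref{Fk} and \eqref{bint} for $k\ge4$. This proves that $\|U(t)\|_{\HH^n}^2\lesssim\e^2+\e_1^3$.

\textbf{Step 2: the variation.} Fix $b\le n$, and let $s=n-b$ and $g=\jp D^{3s/2}\Omega^bf$. Given points $t_0<t_1<\dots$ in $I_m$, let
\[
\phi_j=g(t_{j+1})-g(t_j),\qquad\phi=\sum_j\phi_j\mathbf 1_{[t_j,t_{j+1})},
\]
and
\begin{equation}\label{test}
w'=i\Lambda\,\omega(|D|)^2\jp D^{-3/2}e^{-it\Lambda}\phi .
\end{equation}
The multiplier in \eqref{test} is bounded. Hence, by \eqref{B1},
\[
\|w'\|_Y\lesssim\sup_j\|\phi_j\|_{\HH^0}+\Big(\sum_j\|\jp D^{-3/4}\phi_j\|^2_{\HH^0}\Big)^{1/2}\lesssim\e_1 .
\]
By \eqref{eq},
\[
\sum_j\|\jp D^{-3/4}\phi_j\|_{\HH^0}^2=\sum_k\int_{I_m}\big(\Omega^bF_k(U,\dots,U),\jp D^{3s/2}w'\big)dt .
\]
The right-hand side is $O(\e_1^3)$, by Corollary \ref{cor} for $k=3$, and by \eqref{Fk} and \eqref{bint} for $k\ge4$. Therefore $[\jp D^{-3/4}f]_{I_m,\HH^n}\lesssim\e_1^{3/2}$, which completes the proof. \qed

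\section{Dispersive analysis: proof of Proposition \ref{PD}}\label{S7}

The bound in $L^2L^\infty$ follows from \eqref{bint}. To estimate $[f]_{I_m,\HH^0}$ we argue by duality. Let $\phi=\sum_j\phi_j\mathbf 1_{[t_j,t_{j+1})}$ with $\sum_j\|\phi_j\|^2_{\HH^0}\le1$. Define $w'$ by \eqref{test}, so that $\|w'\|_Y\lesssim1$. We have to show that
\begin{equation}\label{goal}
\Big|\sum_k\int_{I_m}\big(F_k(U,\dots,U),\jp D^{3/2}w'\big)dt\Big|\lesssim\e_1^2m^{-M}.
\end{equation}

By Lemma \ref{prod} and \eqref{L2Linf}, the terms with $k\ge4$ contribute at most
\[
C\e_1\|U\|_{L^2(I_m;\BB^0)}^2\lesssim m^{C_0}\delta_{C_0}^2 .
\]
For $k=3$ we write
\[
H_3(U,U,\cdot)=H_3(U^s,U+U^r,\cdot)+H_3(U^r,U^r,\cdot).
\]
We decompose dyadically, move the $3/2$ derivatives from $w'$ to the input with the higher frequency, and apply \eqref{dyad} with $j=1$ to the first factor. By Lemma \ref{dec},
\[
\|\jp D^{3/2}(U+U^r)\|_Y\lesssim\e_1,\qquad\|\jp D^{3/2}U^r\|_Y\lesssim\delta_1 .
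\]
After summation using \eqref{csum}, the two terms contribute at most $Cm^{C_0}\e_1^2\Theta^{-1}$ and $Cm^{C_0}\delta_{C_0}^2$. Finally,
\[
m^{C_0}\delta_{C_0}^2=\e_1^2\,m^{C_0-\frac43(M-1)(1-\frac{C_0}{n-1})}\le\e_1^2m^{-M},
\]
since $M$ and $n$ are large compared to $C_0$. This proves \eqref{goal}. \qed

\section{Analysis of the dispersion relation}\label{S8}

The function $\lambda$ extends to an odd, increasing, real-analytic function on $\R$, with $\lambda'(0)=1$ and $\lambda'''(0)=3\beta-1<0$. Up to exponentially small errors, it is equal to $(r+\beta r^3)^{1/2}$ for large $r$.

\begin{lemma}\label{convex}
The function $\lambda''$ has exactly one zero $\gamma_0$ in $(0,\infty)$, and $\lambda'''(\gamma_0)>0$. In particular, there is a unique $\gamma_*>0$ with $\lambda'(\gamma_*)=1$, and $\lambda''(\gamma_*)>0$.
\end{lemma}

\begin{proof}
The function $\lambda''$ is negative near $0$ and positive near $\infty$. So it suffices to show that its derivative is positive at each of its zeros. In this proof only, let $x=2r$ and
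\[
y=\frac{\beta r^2}{1+\beta r^2},\qquad s=\frac x{\sinh x},\qquad a=1-s^2,\qquad b=s(x\coth x-1).
\]
We have $0<b\le a<1$. Indeed, $x(x\cosh x-\sinh x)\le\sinh^2x-x^2$, as one sees by comparing Taylor coefficients. A dot denotes $r\partial_r$. Then
\[
2\dot\lambda/\lambda=1+2y+s,\qquad\dot y=2y(1-y),\qquad\dot s=-b,\qquad\dot b=b+sa-b^2/s .
\]
It follows that
\[
Q:=4r^2\lambda''/\lambda=4y(2+s-y)-a-2b .
\]

Assume that $Q=0$. The function $4y(2+s-y)$ is increasing for $y\in(0,1)$, and $a+2b<3$, so $y<1/2$. Hence $y\le(a+2b)/k$, where $k=6+4s$. We differentiate $Q$ and use the equation $Q=0$ to get
\begin{align*}
\frac{\dot Q}2&=\frac{a(a+b)}{1+s}+\frac{b^2}s-y(a+4b)-4y^2(1-y)\\
&\ge\frac{a(a+b)}{1+s}+\frac{b^2}s-\frac{(k+4)a^2+(6k+16)ab+(8k+16)b^2}{k^2}.
\end{align*}
The coefficient of $b^2$ is nonnegative, because $k^2-s(8k+16)=36-16s-16s^2>0$. The remaining terms form an affine function of $b\in[0,a]$. It is positive at $b=0$, because $k^2>(1+s)(k+4)$. It is positive at $b=a$, because $2k^2-(1+s)(7k+20)=10+6s+4s^2$. Thus $\dot Q>0$.
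\end{proof}

\begin{lemma}\label{coll}
(i) If $r,s>0$ and $\lambda'(r)=\lambda'(r+s)$, then $\lambda(r+s)<\lambda(r)+\lambda(s)$.

(ii) The equations $\lambda'(r)=\lambda'(s)=\lambda'(r+s)$ have exactly one positive solution, $r=s=\gamma_e$. At $(\gamma_e,\gamma_e,2\gamma_e)$ the phase $\Phi$ is nonzero for every choice of signs.
\end{lemma}

\begin{proof}
(i) Let $v=\lambda'(r)$ and $d=\min(r,s)$. By Lemma \ref{convex}, $\lambda'>v$ on $(0,r)$ and $\lambda'<v$ on $(r,r+s)$. Hence $\lambda(r+s)-\lambda(r+s-d)<vd<\lambda(d)$.

(ii) The function $\lambda'$ takes each value at most twice on $(0,\infty)$, so $r=s\in(\gamma_0/2,\gamma_0)$. On this interval $\lambda'(2r)-\lambda'(r)$ is increasing and changes sign. The last claim follows from (i).
\end{proof}

\begin{lemma}\label{transv}
Let $r_a\le r_b\le r_c$, $v_j=\lambda'(r_j)$ and $\varpi=\prod_j\min(1,r_j)$. Assume that $0\le r_a+r_b-r_c\le c_0r_a\varpi$, with $c_0$ small. Then $v_c-v_a\gtrsim r_c^{1/2}$ if $r_c$ is large. If $r_c$ is bounded and the triple lies outside a fixed neighborhood of the exceptional triple, then $\max_{i,j}|v_i-v_j|\gtrsim\varpi$.
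\end{lemma}

\begin{proof}
We have $r_c\ge3r_a/2$, which gives the first claim. For the second claim we may assume that $r_c=r_a+r_b$, since this changes $v_c$ by $O(c_0\varpi)$.

If $r_b$ is small, then $|v_c-v_a|\gtrsim r_b^2\gtrsim\varpi$, because $\lambda'''(0)\ne0$. Assume next that $r_b\approx1$ and $r_a$ is small. If $r_b$ is not close to $\gamma_*$, then $|v_b-v_a|\gtrsim1$. If $r_b$ is close to $\gamma_*$, then $v_c-v_b\gtrsim r_a$. In the remaining case $r_a\approx r_b\approx1$, we use Lemma \ref{coll} (ii) and compactness.
\end{proof}

\section{The function $\Upsilon$}\label{S9}

Recall that $\xi=\xi_2$, $\eta=\xi_3$, and $\Upsilon=\nabla^2_{\xi,\eta}\Phi[\nabla_\xi^\perp\Phi,\nabla_\eta^\perp\Phi]$. We use the signed variables $\rho_j=\iota_jr_j$, and set $e_j=\xi_j/\rho_j$ and $v_j=\lambda'(\rho_j)$. Then $\Phi=\sum_j\lambda(\rho_j)$, and
\[
\nabla_\xi\Phi=v_2e_2-v_1e_1,\qquad\nabla_\eta\Phi=v_3e_3-v_1e_1.
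\]
The matrix $\nabla^2_{\xi,\eta}\Phi$ has eigenvalues $\lambda''(\rho_1)$ and $v_1/\rho_1$ in the directions $e_1$ and $e_1^\perp$. With $c_j=e_1\cdot e_j$ and $s_j=e_1^\perp\cdot e_j$, we obtain
\begin{equation}\label{Ups}
\Upsilon=\lambda''(\rho_1)v_2v_3s_2s_3+\frac{v_1}{\rho_1}(v_2c_2-v_1)(v_3c_3-v_1).
\end{equation}
Let
\[
d_2=2\rho_1\rho_2c_2=\rho_3^2-\rho_1^2-\rho_2^2,\qquad d_3=2\rho_1\rho_3c_3=\rho_2^2-\rho_1^2-\rho_3^2 .
\]
Since $\rho_2s_2+\rho_3s_3=0$, the function $\widetilde\Upsilon:=4\rho_1^3\rho_2\rho_3\Upsilon$ is given by
\begin{equation}\label{Upst}
\widetilde\Upsilon=-\lambda''(\rho_1)v_2v_3\rho_1(4\rho_1^2\rho_2^2-d_2^2)+v_1(v_2d_2-2v_1\rho_1\rho_2)(v_3d_3-2v_1\rho_1\rho_3).
\end{equation}
This formula defines a real-analytic function on all of $\R^3$, which is symmetric in the indices $2$ and $3$.

\begin{lemma}\label{sub}
There are constants $C_1$ and $k$, depending only on $\beta$, with the following property. For $\rho_1,\rho_2\in\R$, define $\rho_3$ by $\sum_j\lambda(\rho_j)=0$. If $R$ is large, $\rho_2\ne0$ and $0<\sigma<1$, then
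\[
\big|\{\rho_1\in[-2R,2R]:|\widetilde\Upsilon|\le\sigma\min(1,|\rho_2|)^k\}\big|\le R^{C_1}\sigma^{R^{-C_1}} .
\]
\end{lemma}

\begin{proof}
Let $E_j=\lambda(\rho_j)$, and regard $\widetilde\Upsilon$ as a function $Z(E_1,E_2)$. By symmetry we may assume that $\rho_2>0$.

\textbf{Step 1.} We show that $Z(\cdot,E_2)$ does not vanish identically.

Assume that $\rho_2<\gamma_*$. The function $s\mapsto\lambda(s+\rho_2)-\lambda(s)-\lambda(\rho_2)$ is negative for small $s>0$ and positive for large $s$. Let $s$ be a positive zero, and take $\rho_3=s$ and $\rho_1=-s-\rho_2$. Then $c_2=c_3=1$ and $s_2=s_3=0$, so $\Upsilon=v_1(v_2-v_1)(v_3-v_1)/\rho_1$. This is nonzero by Lemma \ref{coll} (i).

Assume that $\rho_2>\gamma_*$, so that $v_2>1$, and let $\rho_1\to0$. Then $c_2,c_3\to1/v_2$, so the three frequencies form a genuine triangle. Let $\phi(s)=\lambda(|\xi_2+se_1|)$. The resonance condition is $\phi(\rho_1)-\phi(0)=\lambda(\rho_1)$. Therefore
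\begin{align*}
v_2c_2=\phi'(0)&=v_1-\rho_1\phi''(0)/2+O(\rho_1^2),\\
v_3c_3=\phi'(\rho_1)&=v_1+\rho_1\phi''(0)/2+O(\rho_1^2).
\end{align*}
Moreover, $\phi''(0)$ tends to $\nu:=\lambda''(\rho_2)v_2^{-2}+v_2\rho_2^{-1}(1-v_2^{-2})$. By \eqref{Ups},
\begin{equation}\label{taylor}
\widetilde\Upsilon=\rho_1^4\rho_2^2\big[4(1-3\beta)(v_2^2-1)+\nu^2\big]+O(\rho_1^5).
\end{equation}
By continuity of the Taylor coefficients, this also holds at $\rho_2=\gamma_*$, where $\nu=\lambda''(\gamma_*)\neq0$. So the coefficient of $\rho_1^4$ is $\gtrsim\rho_2^3$ for all $\rho_2\ge\gamma_*$.

\textbf{Step 2.} We now bound $Z$ from above and from below. The function $\lambda$ is holomorphic in a region $\{|\Im\rho|<c\jp{\Re\rho}\}$, where $|\lambda'|\approx\jp\rho^{1/2}$ and $\lambda'$ has small argument. So $\lambda^{-1}$ is holomorphic, with bounded derivative, in a region of the same form. Thus $Z(\cdot,E_2)$ is holomorphic in
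\[
\mathcal O=\big\{|E_1|<2R^2,\ |\Im E_1|<c\min(\jp{\Re E_1},\jp{\Re E_1+E_2})\big\}.
\]
In $\mathcal O$ we have $|\rho_1|+|\rho_2+\rho_3|\lesssim R^2$, so \eqref{Upst} gives $|Z|\le R^C\jp{\rho_2}^3$. This also holds for small complex $E_2$.

Let $E_2^k$ be the largest power of $E_2$ that divides $Z$, and let $\mathsf n=\min(1,\rho_2)^k\jp{\rho_2}^3$. Let $\mathbb D_0$ be a small fixed disc centered at $0$. We claim that
\[
\sup_{\mathcal O}|Z(\cdot,E_2)|\le R^C\mathsf n,\qquad\sup_{\mathbb D_0}|Z(\cdot,E_2)|\gtrsim\mathsf n .
\]
For small $\rho_2$, the upper bound follows from the maximum principle applied to $Z/E_2^k$, and the lower bound follows from the choice of $k$. For $\rho_2\approx1$, the lower bound follows from Step 1 and compactness. For large $\rho_2$, it follows from \eqref{taylor} and Cauchy's inequality.

\textbf{Step 3.} Let $\mathsf Z=Z(\cdot,E_2)/(R^C\mathsf n)$, so that $|\mathsf Z|\le1$ in $\mathcal O$. We cover $[-R^2,R^2]$ by a chain of $O(\log R)$ discs $\mathbb D$ centered on the real axis, one of which is $\mathbb D_0$. We can arrange that $10\mathbb D\subset\mathcal O$, and that consecutive discs overlap and have comparable radii.

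By the three circles theorem, the quantity $1-\log\sup_{\mathbb D}|\mathsf Z|$ grows by at most a constant factor from one disc to the next. It is $O(\log R)$ for $\mathbb D_0$, so it is at most $R^{C'}$ for all the discs.

We now use the following consequence of Cartan's lemma (see \cite[Lecture 11]{Le}). If $|\mathsf Z|\le1$ in $10\mathbb D$ and $\sup_{\mathbb D}|\mathsf Z|\ge e^{-A}$ with $A\ge1$, then
\[
|\{E\in\mathbb D\cap\R:|\mathsf Z(E)|\le\sigma\}|\lesssim\mathrm{diam}(\mathbb D)\,\sigma^{c/A}.
\]
The lemma follows by summing over the discs, since $d\rho_1\lesssim dE_1$.
\end{proof}

\appendix
\section{The Dirichlet--Neumann operator}

\begin{proposition}\label{DN}
If $\|U\|_{L^2}<\infty$ and $\|U\|_{\BB^0}$ is small, then $H(U)=\frac12\|U\|_{L^2}^2+\sum_{k\ge3}H_k(U,\dots,U)$. The forms $H_k$ are symmetric, invariant under translations and rotations, and satisfy \eqref{Hk}.
\end{proposition}

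\begin{proof}
Let $\Sigma=\R^2\times(-1,0)$, and let
\[
X=\nabla_{x,y}\frac{\cosh((y+1)|D|)}{\cosh|D|}\psi .
\]
Then $\|X\|_{L^2(\Sigma)}=\|q(|D|)\psi\|_{L^2}$. Estimating each dyadic piece, we see that $h$, $\nabla h$ and $X$ are bounded in $L^2(\Sigma)$ by $C\|U\|_{L^2}$, and in $C^{1/2}(\overline\Sigma)$ by $C\|U\|_{\BB^0}$. The potential energy is the integral of an analytic function of $(h,\nabla h)$, so its Taylor terms satisfy \eqref{Hk}.

For the kinetic energy we use the change of variables $(x,y)\mapsto(x,y+(1+y)h)$. The Dirichlet principle gives
\[
\int\psi\,G(h)\psi\,dx=\min_{u|_{y=0}=0}\int_\Sigma(I+\mathcal Q)(X+\nabla u)\cdot(X+\nabla u).
\]
Here $\mathcal Q$ is a symmetric matrix, which is analytic in $(h,\nabla h)$, polynomial in $y$, and vanishes when $h=0$ and $\nabla h=0$. Let $\Pi$ be the orthogonal projection of $L^2(\Sigma)^3$ onto $\{\nabla u:u\in H^1(\Sigma),\ u|_{y=0}=0\}$. We have $\Pi X=0$. Solving the minimization problem by a Neumann series, we find
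\begin{equation}\label{chain}
\int\psi\,G(h)\psi\,dx=\|X\|_{L^2(\Sigma)}^2+\sum_{j\ge0}(-1)^j\int_\Sigma X\cdot\mathcal Q(\Pi\mathcal Q)^jX .
\end{equation}

The projection $\Pi$ is also bounded in the norm of $C^{1/2}(\overline\Sigma)$. Indeed, $\Pi V=\nabla u$, where $\mathrm{div}(\nabla u-V)=0$, with a Dirichlet condition at $y=0$ and a conormal condition at $y=-1$. The Poincaré inequality in $y$ and an energy estimate with the weight $e^{-c|x-x_0|}$ bound the $H^1$ norm of $u$ on unit cylinders by $C\|V\|_{L^\infty}$. The local Schauder estimates for equations in divergence form then give the claim.

We now expand $\mathcal Q$ in \eqref{chain}. The part of degree $k$ is a sum of at most $C^k$ chains of multiplications and projections. Choose any two of the $k$ arguments to be measured in $L^2$. The parts of the chain that lie outside these two arguments are bounded in $C^{1/2}$, and hence in $L^\infty$. The part that lies between them is a bounded operator on $L^2$. This gives \eqref{Hk}, and the bound is preserved by symmetrization. The invariances are clear from the construction.
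\end{proof}

\end{document}
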